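\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\defn}[1]{\textbf{#1}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Vb}{\overline{V}}
\newcommand{\Yt}{\widetilde{Y}}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}

\title{Freiman's $3k-4$ theorem for long linear codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
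Let $C$ be a linear code of dimension $k$ and Singleton defect $s$ whose Schur square has dimension $2k-1+\gamma\le 3k-4$. We show that, after deleting at most $10(s+1)k^3$ coordinates, $C$ is a subcode of an algebraic geometry code of genus at most $\gamma$ and degree at most $k-1+\gamma$. The bound $3k-4$ is optimal. We deduce this from a theorem on products of two codes. As an application, the Eisenbud--Harris conjecture on points in uniform position holds, in every characteristic, for sets of more than $11k^3$ points in $\PP^{k-1}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\FF$ be a perfect field with algebraic closure $K$. A \defn{code} of length $n$ is a linear subspace $C\subset\FF^n$. We always assume that no coordinate vanishes identically on $C$. If $k=\dim C$, the coordinates define $n$ points of $\PP^{k-1}$, the \defn{columns} of $C$. Let $d(C)$ be the least number of nonzero entries of a nonzero word. The \defn{Singleton defect} of $C$ is $s=n+1-k-d(C)\ge0$, so a nonzero word has at most $k-1+s$ zeros. Codes with $s=0$ are called \defn{MDS}.

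For two codes $A,B\subset\FF^n$, we write $AB$ for the span of the coordinatewise products of their words. The code $C^2$ is the \defn{Schur square} of $C$. Its dimension is the number of conditions that the columns impose on quadrics.

An \defn{algebraic geometry code} is obtained by evaluating the sections of a line bundle $L$ on a smooth, projective, geometrically integral curve over $\FF$ at a list of rational points. We allow repeated points and arbitrary trivializations of the fibres. If the curve has genus $g$, the points are distinct and $2g+1\le\deg L<n/2$, then such a code has Singleton defect at most $g$ and $\dim C^2=2k-1+g$. In analogy with Freiman's $3k-4$ theorem on sets of integers \cite{Freiman}, Couvreur \cite{Couvreur} asked whether, conversely, codes with $\dim C^2\le3k-4$ arise from curves. We give a positive answer for codes that are long compared with $k$ and $s$.

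\begin{theorem}\label{thm:main}
Let $C\subset\FF^n$ be a code of dimension $k\ge3$ and Singleton defect $s$, with $n>10(s+1)k^3$. Suppose that
\[
\dim C^2=2k-1+\gamma\le3k-4.
\]
Then, after deleting at most $10(s+1)k^3$ coordinates, $C$ is a subcode of an algebraic geometry code over $\FF$ given by a curve of genus $g\le\gamma$ and a line bundle $L$ with
\[
\deg L\le k-1+\gamma\qquad\text{and}\qquad h^0(L)\le k+\gamma-g.
\]
\end{theorem}

This will follow from Theorem~\ref{thm:pair}, which treats products of two different codes.

For MDS codes, the case $\gamma=0$ is Castelnuovo's lemma (see also Mirandola and Z\'emor \cite{MZ}), and the case $\gamma=1$ was recently settled by Li and Yuan \cite{LY}. Both results hold for the optimal length and are more precise than ours. The analogue for subspaces of a function field, where the variety is given in advance, was conjectured in \cite{BCZ} and proved by Couvreur and Z\'emor \cite{CZ}. B\'ezout's theorem transfers their result to codes, but only with a bound exponential in $k$. For $\gamma\ge2$ we know of no earlier result of this kind for codes with a smaller bound.

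The same problem is classical in Castelnuovo theory. A finite set $\Gamma$ spanning $\PP^{k-1}_K$ is in \defn{uniform position} if every subset $\Gamma'$ has Hilbert function $h_{\Gamma'}(j)=\min(|\Gamma'|,h_\Gamma(j))$ for all $j$. Suppose that $h_\Gamma(2)=2k-1+\gamma$ with $\gamma\le k-4$. The Eisenbud--Harris conjecture (see \cite{EH,EGH,Petrakiev}) predicts that $\Gamma$ lies on a curve of degree at most $k-1+\gamma$ once $|\Gamma|\ge2k+2\gamma+1$. It is known for $\gamma\le1$, and Petrakiev \cite{Petrakiev} treated the next case under the stronger hypothesis of symmetric position. We obtain the predicted curve for every $\gamma$.

\begin{corollary}\label{cor:uniform}
Let $k\ge3$, and let $\Gamma\subset\PP^{k-1}_K$ be a set of more than $11k^3$ points in uniform position with $h_\Gamma(2)=2k-1+\gamma\le3k-4$. Then $\Gamma$ lies on an integral curve of degree at most $k-1+\gamma$ and arithmetic genus at most $\gamma$.
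\end{corollary}

Our method needs cubically many points, so it does not settle the conjecture in the range $2k+2\gamma+1\le|\Gamma|\le11k^3$. The hypothesis on the square, on the other hand, cannot be weakened.

\begin{example}\label{ex:sharp}
Take $n\gg0$ general points on a surface of minimal degree in $\PP^{k-1}_K$. They are the columns of an MDS code with $\dim C^2=3k-3$. A curve of bounded degree contains only boundedly many of them. Hence Theorem~\ref{thm:main} fails for $\gamma=k-2$, with any function of $k$ in place of $10k^3$.
\end{example}

\section{Proof of the main theorem}

We work over $K$ until the last step. For a vector space $V$, let $\PP(V)$ be the space of lines in $V^*$. A subvariety of $\PP(V)$ is \defn{nondegenerate} if it lies in no hyperplane. For $V\subset K^n$, let $Z(V)$ be the set of coordinates that vanish on $V$. For $i\notin Z(V)$, the $i$-th coordinate defines a point $\pi_V(i)\in\PP(V)$ and a hyperplane $V_i=\{v\in V: v_i=0\}$.

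A \defn{relation} between codes $A$ and $B$ is an element of the kernel of $A\otimes B\to AB$. We regard it as a form of bidegree $(1,1)$ on $\PP(A)\times\PP(B)$.

\begin{theorem}\label{thm:pair}
Let $A,B\subset K^n$ be codes of dimensions $a\ge b\ge3$ and Singleton defects at most $s$. Suppose that $n>N:=10(s+1)a^3$ and
\[
\dim AB=a+b-1+\gamma\qquad\text{with }\gamma\le b-3.
\]
Then there is a unique integral curve $X\subset\PP(A)\times\PP(B)$ on which all relations vanish and which maps birationally onto a nondegenerate curve in each factor. Put $L=\OO_X(1,0)$ and $M=\OO_X(0,1)$. Then:
\begin{enumerate}
\item $\deg L\le a-1+\gamma$ and $\deg M\le b-1+\gamma$;
\item $H^1(X,L)=0$ and $p_a(X)\le\gamma$;
\item $(\pi_A(i),\pi_B(i))$ is a smooth point of $X$ for all but at most $N$ indices $i$.
\end{enumerate}
\end{theorem}

We keep these hypotheses for the proof, which runs as follows. We impose base points on $B$ one at a time, for as long as a general pencil generates most of the product with $A$. At the last such step, almost all columns lie on a degeneracy curve. We then remove the base points again and lift the curve. A Kneser type inequality keeps its degree below $2b$ at every stage.

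\subsection{Admissible subspaces}

For a nonzero subspace $V\subset B$, let $\Rel(V)$ be the kernel of $A\otimes V\to AV$. For $y\in\PP(V)$ put
\[
\Phi_y=\{\ell\in A^*:\ \ell\otimes y\text{ vanishes on }\Rel(V)\},\qquad
\Sigma(V)=\{y\in\PP(V):\Phi_y\ne0\}.
\]
For $i\notin Z(V)$, the $i$-th coordinate on $A$ lies in $\Phi_{\pi_V(i)}$. In particular $\pi_V(i)\in\Sigma(V)$.

The space $\Phi_y$ is dual to the cokernel at $y$ of
\begin{equation}\label{eq:matrix}
\Rel(V)\otimes\OO(-1)\longrightarrow A\otimes\OO,
\end{equation}
which is a matrix of linear forms with $a$ rows. Hence $\Sigma(V)$ is cut out by forms of degree $a$. The \defn{rank} $r(Y)$ of an integral curve $Y\subset\Sigma(V)$ is the minimum of $\dim\Phi_y$ on $Y$. Some minor of size $a-r(Y)$ does not vanish identically on $Y$, so
\begin{equation}\label{eq:special}
\#\{y\in Y:\dim\Phi_y>r(Y)\}\le(a-1)\deg Y.
\end{equation}

A \defn{shortening} of $B$ is a subspace obtained from $B$ by repeatedly replacing $V$ with $V_i$ for some $i\notin Z(V)$.

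\begin{lemma}\label{lem:count}
Every nonzero subspace $U\subset B$ satisfies $|Z(U)|\le b-\dim U+s$. If $V$ is a shortening of $B$ of dimension $m\ge2$, then:
\begin{enumerate}
\item each point of $\PP(V)$ equals $\pi_V(i)$ for at most $s+1$ indices;
\item each hyperplane of $\PP(V)$ contains $\pi_V(i)$ for at most $(s+1)(m-1)$ indices;
\item $\dim AV-a\le\beta_m:=b+m-4$.
\end{enumerate}
\end{lemma}

\begin{proof}
The space $U$ contains a nonzero word with at least $|Z(U)|+\dim U-1$ zeros, which gives the first claim. For (1) and (2), apply it to a hyperplane and to a line of $V$, and subtract $|Z(V)|\ge b-m$. For (3), note that $\dim AV_i<\dim AV$ when $i\notin Z(V)$. Thus $\dim AV-a\le(b-1+\gamma)-(b-m)\le b+m-4$.
\end{proof}

Since $n>(a-1+s)+(b-1+s)$, a nonzero word of $A$ and a nonzero word of $B$ have nonzero product. So $\dim Au=a$ for all $0\ne u\in B$. For a general pair $(u,v)\in V\times V$ we set
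\[
e(V)=\dim AV-\dim(Au+Av).
\]
We call $V$ \defn{admissible} if $e(V)\le\dim V-3$. This forces $\dim V\ge3$.

\begin{lemma}\label{lem:top}
The space $B$ is admissible. So is $A$, when the roles of $A$ and $B$ are exchanged.
\end{lemma}

\begin{proof}
There are $b-1$ coordinates that are linearly independent on both $A$ and $B$. Indeed, once $j\le b-2$ have been chosen, the first claim of Lemma~\ref{lem:count}, applied to $A$ and to $B$, excludes at most $2(j+s)<n$ indices.

Choose $0\ne u\in B$ vanishing at these coordinates, and $v\in B$ vanishing at none of them. Restriction to these coordinates kills $Au$ and maps $Av$ onto $K^{b-1}$. Hence $\dim(Au+Av)\ge a+b-1$, and $e(B)\le\gamma\le b-3$.

Choosing $u,v\in A$ in the same way gives $\dim(Bu+Bv)\ge2b-1$. So $e(A)\le a-b+\gamma\le a-3$.
\end{proof}

\subsection{A bound on the degrees of the curves}

This subsection does not use $a\ge b$, so it also applies with $A$ and $B$ exchanged.

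Let $V\subset B$ be admissible of dimension $m$, and let $Y_1,\dots,Y_t\subset\Sigma(V)$ be distinct nondegenerate integral curves. Let $\Omega$ be the function field of $V\times V$, with generic point $(u,v)$. The generic hyperplane $u=0$ meets each $Y_j$ transversally, in a set $D_j$ of $\deg Y_j$ geometric points that span this hyperplane. The $D_j$ are disjoint and lie over the generic points of the $Y_j$. Their union is a scheme $D=\Spec R$, where $R$ is a finite \'etale $\Omega$-algebra in which $v$ has no zero.

The map $w\mapsto w/v$ sends $V\otimes\Omega$ onto a subspace $\Vb\subset R$ of dimension $m-1$ that contains $1$. Define
\[
\Phi=\Big\{\ell\in A^*\otimes R:\ \sum_j\ell(x_j)\,\frac{w_j}{v}=0\ \text{ for all }\sum_jx_j\otimes w_j\in\Rel(V)\Big\}.
\]
This is an $R$-module of dimension $\sum_jr(Y_j)\deg Y_j$ over $\Omega$. It carries the $\Omega$-linear map
\[
\alpha\colon\Phi\longrightarrow(AV)^*\otimes\Omega,\qquad
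\alpha(\ell)(xw)=\Tr_{R/\Omega}\big(\ell(x)\,w/v\big).
\]

\begin{proposition}\label{prop:kneser}
The map $\alpha$ is injective. Consequently,
\[
\sum_jr(Y_j)\deg Y_j\le\dim AV-a.
\]
\end{proposition}

The proof combines the monodromy argument behind the uniform position principle (see \cite{EH,Rathmann}) with the linear form of Dyson's transform (see \cite{HLX}).

\begin{proof}
Every $\alpha(\ell)$ vanishes on $Au$, so the second claim follows from the first.

We begin by showing that every $c=w/v\in\Vb\setminus\Omega$ generates the $\Omega$-algebra $R$. Otherwise $c$ takes the same value at two distinct geometric points, one in $D_j$ and one in $D_{j'}$, where possibly $j=j'$. The variety
\[
\{(y,y',u,v)\in Y_j\times Y_{j'}\times V\times V:\ y\ne y',\ u(y)=u(y')=0\}
\]
is a vector bundle over an irreducible base, hence irreducible. So the Galois group of $\Omega$ is transitive on the pairs of distinct points in $D_j\times D_{j'}$. It follows that $c$ is constant on $D_j$, with some value $\lambda\in\Omega$. As $D_j$ spans the hyperplane $u=0$, the element $w-\lambda v$ is a multiple of $u$. Thus $c=\lambda$, a contradiction.

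Let $\Lambda_0=\{\ell\in\Phi:\Tr\ell(x)=0\text{ for all }x\in A\}$. The trace form of $R$ is nondegenerate, so $\Lambda_0$ contains no nonzero $R$-submodule. We claim that
\begin{equation}\label{eq:dyson}
\dim\Lambda+\dim U-1\le\dim\Lambda_0
\end{equation}
for all $\Omega$-subspaces $0\ne\Lambda\subset\Phi$ and $U\subset\Vb$ with $1\in U$ and $U\Lambda\subset\Lambda_0$.

We use induction on $\dim U$, the case $\dim U=1$ being clear. If $\dim U\ge2$, then $U$ generates $R$. Since $\Lambda\subset\Lambda_0$ is not an $R$-module, there is an $\ell\in\Lambda$ with $U\ell\not\subset\Lambda$. Put
\[
U'=\{c\in U:c\ell\in\Lambda\},\qquad\Lambda'=\Lambda+U\ell.
\]
Then $1\in U'\subsetneq U$ and $U/U'\cong\Lambda'/\Lambda$. Moreover $U'\Lambda'\subset U\Lambda$, because $U'U\ell=U(U'\ell)$. The induction hypothesis for $(\Lambda',U')$ gives \eqref{eq:dyson}.

Now let $\Lambda=\ker\alpha$, so that $\Vb\Lambda\subset\Lambda_0$. The functionals in $\alpha(\Lambda_0)$ vanish on $Au+Av$. Hence
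\[
\dim\Lambda_0-\dim\Lambda\le e(V)\le m-3.
\]
If $\Lambda\ne0$, this contradicts \eqref{eq:dyson} for $U=\Vb$.
\end{proof}

\begin{corollary}\label{cor:nosurface}
If $V$ is admissible, then $\Sigma(V)$ contains only finitely many nondegenerate integral curves, and no nondegenerate integral surface.
\end{corollary}

\begin{proof}
The first claim is immediate. By Bertini's theorem, the general quadric sections of an integral surface are irreducible, of twice its degree. If the surface is nondegenerate, they therefore lie in no hyperplane, and there are infinitely many of them.
\end{proof}

\subsection{Finding the curves}

Let $V$ be an admissible shortening of $B$, of dimension $m$. An index $i$ is \defn{regular} for $V$ if $i\notin Z(V)$ and $\pi_V(i)$ lies on a nondegenerate integral curve $Y\subset\Sigma(V)$ with $\dim\Phi_{\pi_V(i)}=r(Y)$. We write $\irr(V)$ for the number of indices that are not regular.

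By Lemma~\ref{lem:count} and Proposition~\ref{prop:kneser},
\begin{equation}\label{eq:total}
\sum_Yr(Y)\deg Y\le\beta_m,
\end{equation}
where $Y$ runs over all nondegenerate integral curves in $\Sigma(V)$. Together with \eqref{eq:special}, this shows that
\begin{equation}\label{eq:oncurve}
\#\{i\text{ not regular}:\ \pi_V(i)\text{ lies on such a curve}\}\le(s+1)(a-1)\beta_m.
\end{equation}

\begin{proposition}\label{prop:base}
Let $V$ be an admissible shortening of $B$ such that no $V_i$ with $i\notin Z(V)$ is admissible. Then $\irr(V)\le(s+1)(4a^3+4a^2)$.
\end{proposition}

We recover the points from the derivative of a determinant, as one recovers a variety from its Chow form (cf.\ \cite[Chapter~4]{GKZ}).

\begin{proof}
Let $m=\dim V$ and $\mu=\dim AV-e(V)\le2a$. Thus $\mu$ is the generic rank of
\begin{equation}\label{eq:pencil}
A\oplus A\longrightarrow AV,\qquad(x,x')\longmapsto xu+x'v
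\end{equation}
for $(u,v)\in V\times V$. For $i\notin Z(V)$ we have $e(V_i)\ge m-3$. So on $V_i\times V_i$ the rank of \eqref{eq:pencil} is at most
\[
\dim AV_i-e(V_i)\le\dim AV-(m-2)<\mu.
\]
Let $G$ be the product of the distinct irreducible factors of a nonzero $\mu\times\mu$ minor of \eqref{eq:pencil}. It is a squarefree polynomial on $V\times V$ of degree at most $2a$, and it vanishes on every $V_i\times V_i$.

Choose general $u,v,w\in V$ and put
\[
g(\xi,\eta)=G(u-\xi w,\,v-\eta w),\qquad c_i=(u_i/w_i,\,v_i/w_i)\quad(i\notin Z(V)).
\]
Then $g(c_i)=0$, and $c_i=c_j$ only if $\pi_V(i)=\pi_V(j)$.

We claim that $g=0$ is a reduced plane curve. Since $G$ is squarefree, the locus $G=dG=0$ has codimension at least two. Hence the set
\[
\{(u',v',w)\in V^3:\ G(u',v')=dG_{(u',v')}(w,0)=dG_{(u',v')}(0,w)=0\}
\]
has codimension at least two. So does its preimage in $V^3\times K^2$ under the map $(u,v,w,\xi,\eta)\mapsto(u-\xi w,v-\eta w,w)$, whose fibres are planes. For general $(u,v,w)$, the equations $g=g_\xi=g_\eta=0$ therefore have finitely many solutions. This proves the claim. In particular, the curve has at most $2a$ components and at most $a(2a-1)$ singular points.

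For a general $\varepsilon\in K$, define $\psi(\xi,\eta)\in V^*$ by
\[
\psi(\xi,\eta)(z)=dG_{(u-\xi w,\,v-\eta w)}(z,\varepsilon z).
\]
Its coordinates are polynomials of degree at most $2a-1$. The point $(u-\xi w,v-\eta w)$ belonging to $c_i$ lies in the linear space $V_i\times V_i$, on which $G$ vanishes. So $\psi(c_i)$ vanishes on $V_i$. If $c_i$ is a smooth point of the curve, then
\[
\psi(c_i)(w)=-(g_\xi+\varepsilon g_\eta)(c_i)\ne0.
\]
Thus $\psi$ maps such a point $c_i$ to $\pi_V(i)$.

Consider the components of $g=0$ that contain a smooth point $c_i$. The closures of their images under $\psi$ are points or integral curves in $\PP(V)$, and the curves have total degree at most $2a(2a-1)$. Every index that is not regular belongs to one of the following classes, which we count by Lemma~\ref{lem:count}.
\begin{itemize}
\item $i\in Z(V)$. There are at most $(s+1)(b-m+1)$ such indices.
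\item $c_i$ is singular. There are at most $(s+1)a(2a-1)$.
\item $\pi_V(i)$ lies on an image contained in a hyperplane. There are at most $(s+1)\cdot2a(m-1)$.
\item $\pi_V(i)$ lies on an image curve not contained in $\Sigma(V)$. As $\pi_V(i)\in\Sigma(V)$ and $\Sigma(V)$ is cut out by forms of degree $a$, there are at most $(s+1)\cdot2a^2(2a-1)$.
\item $\pi_V(i)$ lies on a nondegenerate curve in $\Sigma(V)$. By \eqref{eq:oncurve}, there are at most $(s+1)(a-1)\beta_m$.
\end{itemize}
Since $3\le m\le b\le a$, the total is at most $(s+1)(4a^3+4a^2-8a+2)$.
\end{proof}

\subsection{Lifting the curves}

\begin{proposition}\label{prop:lift}
Let $V^+$ and $V=V^+_p$ be admissible shortenings of $B$, of dimensions $m+1$ and $m$. Then
\[
\irr(V^+)\le\irr(V)+(s+1)\,a\,(4\beta_m+1).
\]
\end{proposition}

\begin{proof}
Let $Y\subset\Sigma(V)$ be a nondegenerate integral curve of degree $\delta\ge m-1$ and rank $r$, with normalization $\Yt$. Pull back \eqref{eq:matrix} to $\Yt$, and let $\cF$ be the cokernel modulo torsion. It is a globally generated vector bundle of rank $r$. If $\tilde y$ lies over a point $y$ with $\dim\Phi_y=r$, then the dual of the fibre $\cF_{\tilde y}$ is $\Phi_y$. The kernel of $A\otimes\OO\to\cF$ has rank $a-r$ and contains a subsheaf $\OO(-1)^{a-r}$. Hence
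\[
0\le\varphi:=\deg\cF\le(a-r)\delta.
\]

The inclusion $V\subset V^+$ gives the projection $\PP(V^+)\dashrightarrow\PP(V)$ from the point $\pi_{V^+}(p)$. The cone over $Y$ is a nondegenerate surface in $\PP(V^+)$. Let $T\to\Yt$ be the $\PP^1$-bundle formed by its rulings. Write $f$ for the class of a fibre and $H$ for the hyperplane class of $\PP(V^+)$. Both are nef, and
\[
H^2=\delta,\qquad H\cdot f=1,\qquad f^2=0.
\]

Let $\Delta\subset T$ be the locus where the composite
\[
\Rel(V^+)\otimes\OO_T(-H)\longrightarrow A\otimes\OO_T\longrightarrow\cF\otimes\OO_T
\]
is not surjective. A point $(\tilde y,z)$ lies in $\Delta$ if and only if $\ell\otimes z$ vanishes on $\Rel(V^+)$ for some nonzero $\ell\in\cF_{\tilde y}^*\subset A^*$. This has two consequences.

First, $\Delta$ maps into $\Sigma(V^+)$. So $\Delta\ne T$ by Corollary~\ref{cor:nosurface}.

Second, suppose that $y=\pi_V(i)\in Y$ and $\dim\Phi_y=r$. Then $(\tilde y,\pi_{V^+}(i))\in\Delta$ for each $\tilde y$ over $y$, because we may take for $\ell$ the $i$-th coordinate on $A$. We count these indices $i$ according to the component of $\Delta$ that contains this point.

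The locus $\Delta$ is the base locus of the linear system spanned by the $r\times r$ minors. Its class $\Theta\equiv rH+\varphi f$ is nef. Write the system as a fixed divisor $\Theta_0$ plus a moving part $\Theta_1$. Then $\Theta_1$ is nef, and the number of isolated points of $\Delta$ is at most
\[
\Theta_1^2\le\Theta\cdot\Theta_1\le\Theta^2=r^2\delta+2r\varphi\le2ar\delta-r^2\delta.
\]
Each of them accounts for at most $s+1$ indices.

Next, $\Delta$ contains at most $\Theta\cdot H\le a\delta$ fibres. Each accounts for at most $s+1$ indices, since these indices have the same image in $\PP(V)$.

Finally, $\Delta$ has at most $\Theta\cdot f=r$ other components of dimension one. If the image of such a component lies in a hyperplane of $\PP(V^+)$, it accounts for at most $(s+1)m$ indices. Otherwise its image is a nondegenerate integral curve in $\Sigma(V^+)$.

So $\pi_{V^+}(i)$ lies on a nondegenerate integral curve in $\Sigma(V^+)$ for all our indices, with at most
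\[
(s+1)(2ar\delta-r^2\delta+a\delta+rm)\le(s+1)(3a+1)r\delta
\]
exceptions. Here we used $m\le\delta+1$. Now sum over $Y$ using \eqref{eq:total}, and apply \eqref{eq:oncurve} to $V^+$. The number of indices that are regular for $V$ but not for $V^+$ is at most
\[
(s+1)\big((3a+1)\beta_m+(a-1)(\beta_m+1)\big)\le(s+1)\,a\,(4\beta_m+1).\qedhere
\]
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:pair}]
The space $B$ is admissible by Lemma~\ref{lem:top}. Starting from $B$, replace $V$ by an admissible $V_i$ for as long as there is one. Proposition~\ref{prop:base} applies to the last space, which has dimension at least $3$. Proposition~\ref{prop:lift} applies to every step. Since
\[
\sum_{m=3}^{b-1}(4\beta_m+1)=(b-3)(6b-11)\le(a-3)(6a-11),
\]
we obtain
\begin{equation}\label{eq:irr}
\irr(B)\le(s+1)(10a^3-25a^2+33a)\le N-42(s+1)a.
\end{equation}
In particular, more than $a-1+s$ indices are regular for $B$.

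A nondegenerate curve in $\PP(B)$ has degree at least $b-1$, while $\dim AB-a=b-1+\gamma<2(b-1)$. By Proposition~\ref{prop:kneser}, $\Sigma(B)$ contains exactly one nondegenerate integral curve $Y$. It has rank one and degree at most $b-1+\gamma$.

On the open subset of $Y$ where $\dim\Phi_y=1$, the rule $y\mapsto\Phi_y$ is a morphism to $\PP(A)$. Let $X\subset\PP(A)\times\PP(B)$ be the closure of its graph. All relations vanish on $X$, and $X$ is the only integral curve with this property that maps onto a nondegenerate curve in $\PP(B)$. It contains $(\pi_A(i),\pi_B(i))$ for every regular index $i$.

The image $Y'$ of $X$ in $\PP(A)$ contains $\pi_A(i)$ for more than $a-1+s$ indices, so it is a nondegenerate curve. Exchange $A$ and $B$, and apply Lemma~\ref{lem:top} and Proposition~\ref{prop:kneser}. This gives
\[
r(Y')\deg Y'\le a-1+\gamma<2(a-1).
\]
Thus $r(Y')=1$. So $X$ is also a graph over an open subset of $Y'$, and $X\to Y'$ is birational. This proves the first assertion and (1).

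For (2), extend scalars to $\Omega$ and let $D\subset X$ be the divisor of the generic section $u\in B\otimes\Omega$. It maps isomorphically to the generic hyperplane section of $Y$. Since $r(Y)=1$, the injectivity of $\alpha$ says precisely that
\[
A\otimes B\otimes\Omega\longrightarrow H^0(D,L\otimes M)
\]
is surjective. Multiplying by powers of $v$, we see that $H^0(X,L\otimes M^j)\to H^0(D,L\otimes M^j)$ is surjective for all $j\ge1$. Hence the maps $H^1(X,L\otimes M^{j-1})\to H^1(X,L\otimes M^j)$ are injective for $j\ge1$. As $M$ is ample, $H^1(X,L)=0$. Therefore
\[
a\le h^0(X,L)=\deg L+1-p_a(X)\le a+\gamma-p_a(X),
\]
and $p_a(X)\le\gamma$.

It follows that $X$ has at most $\gamma<a$ singular points, each of which accounts for at most $s+1$ indices. Now (3) follows from \eqref{eq:irr}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Extension of scalars does not change $k$, $s$ or $\gamma$. Apply Theorem~\ref{thm:pair} to $A=B=C\otimes K$. The tensors $x\otimes x'-x'\otimes x$ are relations, so $X$ lies in the diagonal, and we regard it as a curve in $\PP^{k-1}_K$. By uniqueness it is stable under the Galois group of the perfect field $\FF$, hence defined over $\FF$.

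Delete the coordinates whose columns are not smooth points of $X$. The remaining columns lift to rational points of the normalization $\widetilde X$, which has genus $g\le\gamma$. The words of the resulting code are evaluations of sections of the pullback of $\OO_X(1)$. This pullback has degree at most $k-1+\gamma$, and it is nonspecial because $H^1(X,\OO_X(1))=0$. The Riemann--Roch theorem gives the bound on $h^0$.
\end{proof}

\begin{remark}
Some hypothesis on the Singleton defect is necessary. For $k\ge5$, take a plane in $\PP^{k-1}$ and a rational normal curve in a complementary $\PP^{k-4}$, and choose $n/2$ general points on each. For $n\gg0$ the square has dimension $2k-1$, but a curve of bounded degree contains only boundedly many of the points in the plane. Compare \cite[Example~14]{Couvreur}.
\end{remark}

\section{Further discussion}

\subsection{Applications of Theorem~\ref{thm:pair}}

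In the situation of Theorem~\ref{thm:main}, let $X\subset\PP^{k-1}_K$ be the curve constructed in its proof. We can decide from $C$ whether all columns lie on $X$. We use the theorem of Gruson, Lazarsfeld and Peskine \cite{GLP}: in any characteristic, a nondegenerate integral curve of degree $\delta$ in $\PP^{k-1}$ is cut out by forms of degree $\delta-k+3$. In particular, $X$ is cut out by forms of degree $\gamma+2$.

\begin{corollary}
In Theorem~\ref{thm:main}, assume that $n>11(s+1)k^3$. Then all columns of $C$ lie on $X$ if and only if $d(C^{\gamma+2})>10(s+1)k^3$.
\end{corollary}

\begin{proof}
Suppose that some column is not on $X$. A form of degree $\gamma+2$ that vanishes on $X$, but not at this column, gives a nonzero word of weight at most $10(s+1)k^3$.

Suppose that all columns are on $X$. By B\'ezout's theorem, a nonzero word of $C^{\gamma+2}$ has at most $(s+1)(\gamma+2)(k-1+\gamma)\le(s+1)k^3$ zeros.
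\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:uniform}]
The points of $\Gamma$ are the columns of an MDS code over $K$. Let $X$ be its curve, and put $\Gamma'=\Gamma\cap X$ and $j=\gamma+2$. Then
\[
h_{\Gamma'}(j)\le h_X(j)\le j\deg X+1<k^3<|\Gamma'|.
\]
Uniform position forces $h_{\Gamma'}(j)=h_\Gamma(j)$. So every form of degree $j$ that vanishes on $X$ vanishes on $\Gamma$, and $\Gamma\subset X$.
\end{proof}

\begin{remark}
(1) Let $S$ be a space of rational functions of dimension $k\ge3$ on an integral variety over $K$, with $\dim S^2=2k-1+\gamma\le3k-4$. Evaluation at many general points gives an MDS code with the same relations as $S$. The image of the variety in $\PP(S)$ is nondegenerate and lies in $\Sigma(S)$. If it had dimension at least two, repeated general quadric sections would give a nondegenerate surface in $\Sigma(S)$, contradicting Corollary~\ref{cor:nosurface}. So the image is $X$. This recovers the theorem of Couvreur and Z\'emor \cite{CZ} over algebraically closed fields.

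(2) Eisenbud and Harris \cite{EH}, and Li and Yuan \cite{LY} for $\gamma=1$, first place the points on a rational normal scroll and then look for a curve on it. They work with very few points. Our use of subspaces with base points comes from this tradition. Having more points allows us to replace the analysis of the scroll by Proposition~\ref{prop:kneser} and B\'ezout's theorem.
\end{remark}

\subsection{About the hypotheses}

We close with two examples, which concern the deleted coordinates and the length.

\begin{example}[cf.\ \cite{LY}]
Let $k\ge4$. Take many general points on a rational normal curve in $\PP^{k-1}$, together with one general point of $\PP^{k-1}$. The resulting code is MDS with $\gamma=1$. By uniqueness, $X$ is the rational normal curve, and it misses the last column. So the exceptional indices in Theorem~\ref{thm:pair} cannot be avoided, however large $n$ is.
\end{example}

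\begin{example}
In characteristic zero, take a general quadric section of a general canonical curve of genus $k\ge5$. It consists of $4k-4$ points in uniform position that impose $3k-4$ conditions on quadrics, and the quadrics through these points cut out a finite set. So the curve $X$ of Theorem~\ref{thm:pair} need not exist when $n=4k-4$. We do not know whether it always exists for MDS codes once $n$ exceeds a linear function of $k$.
\end{example}

\end{document}
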